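\documentclass[11pt,oneside]{article}
\usepackage[b5paper,top=1.2in,left=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}
\title{The unitary solutions of the quantum pentagon relation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
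We find all measurable functions of modulus one on the real line that satisfy the Faddeev--Kashaev pentagon relation. No regularity or asymptotic condition is assumed. Up to reflection, the nonconstant solutions are Faddeev's quantum dilogarithms $\Phi_b$, with $b$ real or $|b|=1$, and exactly one further function, which is built from the weights of the $E_8$ singularity. The proof recovers the coproduct of the quantum plane, together with its deformation parameter, from the pentagon relation alone.
\end{abstract}

\tableofcontents

\section{Introduction}

The quantum plane is generated by positive self-adjoint operators $X,Y$ with $XY=q^2YX$, where $q=e^{\pi ib^2}$. It deforms the $ax+b$ group, and its representation theory is governed by one special function, Faddeev's quantum dilogarithm $\Phi_b$ \cite{Fa}. This function gives the intertwiners of tensor products \cite{FK} and the multiplicative unitary \cite{WZ}. Ip \cite{Ip} showed that both reduce, as $q\to1$, to the gamma function formulas of the classical group. From the quantum plane the function passes to quantum Teichm\"uller theory \cite{Ka}, to invariants of 3-manifolds \cite{AK1}, and to split real quantum groups of higher rank \cite{DJM}.

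These constructions rest on two facts: $\Phi_b$ has modulus one on $\R$, and it solves the pentagon relation
\begin{equation}\label{pent}
f(\bp)f(\bx)=f(\bx)f(\bx+\bp)f(\bp),
\end{equation}
where $\bx$ is multiplication by $x$ and $\bp=\frac1{2\pi i}\frac d{dx}$ on $L^2(\R)$. The parameter $q$ does not appear in \eqref{pent}. So one may ask whether the pentagon relation already forces the quantum plane, or whether there are other quantizations of the same kind.

The classical counterpart of this question was answered by Bloch \cite{Bl}, who characterized the dilogarithm among measurable functions by its five-term relation. The quantum relation goes back to Faddeev and Kashaev \cite{FKa}, and proofs for $\Phi_b$ are in \cite{FKV,Go,Wo}. Woronowicz \cite{Wo} classified the solutions of the quantum exponential equation, in which $q$ and the sum $X+Y$ are given in advance. Andersen and Kashaev \cite{AK2} made the pentagon relation, together with an inversion relation, the definition of a quantum dilogarithm over a locally compact abelian group; examples over local fields were studied in \cite{GK}. To our knowledge the solutions over $\R$ have not been classified, and Faddeev's were the only nonconstant ones known.

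In this paper we give the classification. It contains an exceptional member,
\begin{equation}\label{Psi}
\Psi(x)=\exp\int_{\R+i0}\frac{e^{-2ixw}\,\sinh(dw)}{4\sinh\frac{dw}2\,\sinh\frac{dw}3\,\sinh\frac{dw}5}\,\frac{\mathrm dw}w,\qquad d=\sqrt{30}.
\end{equation}

\begin{Thm}\label{main}
Let $f$ be a measurable function on $\R$ with $|f|=1$. Then \eqref{pent} holds if and only if either $f=1$ a.e., or one of $f(x)$, $f(-x)$ agrees a.e.\ with
\begin{enumerate}[(a)]
\item $\Phi_b(x)$ with $0<b\le1$, or
\item $\Phi_b(x)$ with $b=e^{i\theta}$, $0<\theta<\pi/2$, or
\item $\Psi(x)$.
\end{enumerate}
\end{Thm}

The integrand of \eqref{Psi} contains the Hilbert series of the $E_8$ singularity $x^2+y^3+z^5=0$ in the place where $\Phi_b$ has that of $\C^2$. While $\Phi_b$ satisfies two difference equations, which give rise to the modular double, $\Psi$ satisfies three. Functions of this shape occur in physics as one-loop determinants on Seifert manifolds, here the Poincar\'e sphere. They were computed and used to test dualities by Closset, Kim and Willett \cite{CKW}, so the function itself should be regarded as implicit in that work. We prove the operator identity for $\Psi$ directly, by the periodicity method familiar from the tau-beta integral for $\Phi_b$ \cite{PT,Vo}.

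The main work is the converse. We read \eqref{pent} as saying that $f$ is a character of a Banach algebra. Shilov's idempotent theorem produces characters close to the trivial one, and their behaviour under translation forces $f$ to tend to $1$ at one end of the line. The use of Gelfand theory is modelled on Taylor's work on measure algebras \cite{Ta}. We then rescale $f-1$ along P\'olya peaks \cite{Ed}. The limit yields an exponent $\beta$ such that the operator $\bz=f(\bp)\bx f(\bp)^*$ satisfies
\begin{equation}\label{plane}
e^{2\pi\beta\bz}\psi=e^{2\pi\beta\bx}\psi+e^{2\pi\beta(\bx+\bp)}\psi
\end{equation}
on Gaussian vectors $\psi$. This is the coproduct of the quantum plane. Finally, counting the roots of a polynomial leaves only $\Phi_\beta$ and one function with $\beta^2=6/5$.

Section \ref{special} introduces the special functions. In Section \ref{exist} we take the Fourier transform of the pentagon relation and verify it for $\Psi$. Section \ref{char} studies the characters and finds the limit of a solution at infinity. In Section \ref{recover} we derive \eqref{plane}. Section \ref{class} completes the classification and restates it for multiplicative unitaries.

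\section{$q$-Special Functions}\label{special}

\subsection{Definitions}

We write $(\,,)$ for the inner product of $L^2(\R)$, antilinear in the first variable. We put
\[
\langle g,\rho\rangle=\int g\rho,\quad g_t(x)=g(x+t),\quad \hat g(s)=\int g(x)e^{-2\pi isx}dx,\quad \check\rho(s)=\hat\rho(-s).
\]
Let $\cS$ be the Schwartz space. Let $\cW\subset\cS$ be the span of the functions $e^{-Ax^2+Bx}P(x)$ with $A>0$, $B\in\C$ and $P$ a polynomial.

Given $f$ with $|f|=1$, set
\[
\by=\bx+\bp=e^{\pi i\bp^2}\bx e^{-\pi i\bp^2},\qquad \bz=f(\bp)\bx f(\bp)^*.
\]
Then \eqref{pent} reads $f(\bz)=f(\bx)f(\by)$. In the spectral representations of $\by$ and $\bz$, a vector $\psi$ becomes $\psi_y=e^{-\pi i\bp^2}\psi$ and $\psi_z=f(\bp)^*\psi$. Conjugation by $e^{2\pi it\bp}$ adds $t$ to each of $\bx,\by,\bz$. Conjugation by the parity operator shows that $f(-x)$ solves \eqref{pent} whenever $f(x)$ does.

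\begin{Def}
For $\Re b>0$ and $|\Im x|<\frac12\Re(b+b^{-1})$, let
\[
\Phi_b(x)=\exp\int_{\R+i0}\frac{e^{-2ixw}}{4\sinh(bw)\sinh(w/b)}\frac{\mathrm dw}w.
\]
In the notation of \cite{Ip}, $\Phi_b(x)=g_b(e^{2\pi bx})$.
\end{Def}

\begin{Prop}[\cite{FKV,AK1}]\label{Phi}
The function $\Phi_b=\Phi_{1/b}$ extends meromorphically to $\C$ and has the following properties.
\begin{enumerate}[(a)]
\item Its zeros, with multiplicity, are $-i(b/2+mb+\sigma/b)$ for $m\in\Z_{\ge0}$, $\sigma\in\frac12+\Z_{\ge0}$. Its poles are their negatives.
\item For $\beta=b^{\pm1}$, the function $f=\Phi_b$ satisfies
\begin{equation}\label{diff}
f(x)=(1+e^{2\pi\beta x+\pi i\beta^2})f(x+i\beta).
\end{equation}
\item For some constant $\kappa$, it satisfies the inversion relation
\begin{equation}\label{inv}
f(x)f(-x)=\kappa e^{\pi ix^2}.
\end{equation}
\item $\Phi_b(x)\to1$ as $\Re x\to-\infty$, uniformly in horizontal strips.
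\item If $b>0$ or $|b|=1$, then $|\Phi_b|=1$ on $\R$ and $\Phi_b$ solves \eqref{pent}.
\end{enumerate}
\end{Prop}

\subsection{The exceptional function}

Put $d=\sqrt{30}$ and $(\beta_1,\beta_2,\beta_3)=(6,10,15)/d$. Thus $\beta_1^2=6/5$ and $\beta_1^{-1}=5/d$.

\begin{Prop}\label{PsiProp}
\begin{enumerate}[(a)]
\item We have
\begin{equation}\label{Psirat}
\Psi(x)=\Phi_{\beta_1}(x)\,\frac{1+e^{-5\pi i/6}e^{2\pi x/\beta_1}}{1+e^{5\pi i/6}e^{2\pi x/\beta_1}}.
\end{equation}
So $\Psi$ is meromorphic, has modulus one on $\R$, and satisfies \eqref{inv}. Its zeros are $-\frac id(\frac12+6m+5n)$ for $m\ge0$ and $n\in\{0,2,3,4,\dots\}$. Its poles are their negatives.
\item For $\Re x<0$ we have $\log\Psi(x)=\sum_{m\ge6}(c_m+c_m'x)e^{2\pi mx/d}$, with bounded coefficients.
\item $\Psi$ satisfies \eqref{diff} for each of $\beta=\beta_1,\beta_2,\beta_3$.
\end{enumerate}
\end{Prop}

\begin{proof}
The elementary identity
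\[
\frac{\sinh30\tau}{\sinh6\tau\,\sinh10\tau\,\sinh15\tau}=\frac{2\cosh10\tau-1}{\sinh6\tau\,\sinh5\tau},\qquad\tau=w/d,
\]
gives $\Psi(x)=\Phi_{\beta_1}(x+i/\beta_1)\Phi_{\beta_1}(x-i/\beta_1)/\Phi_{\beta_1}(x)$. Part (a) now follows from Proposition \ref{Phi}.

The ratio of hyperbolic sines in \eqref{Psi} is periodic in the imaginary direction. Its poles in the upper half plane have order at most two, and lie at $w=\pi im/d$ with $m$ divisible by $6$, $10$ or $15$. Moving the contour upwards gives (b) near the negative real axis, and hence for all $\Re x<0$.

For (c), write $\beta=aa'/d$ with distinct $a,a'\in\{2,3,5\}$. For $\Re x<0$, the difference $\log\Psi(x-\frac{i\beta}2)-\log\Psi(x+\frac{i\beta}2)$ is $-2\pi i$ times the sum of the residues in the upper half plane of
\[
\frac{e^{-2ixw}}w\cdot\frac{\sinh(dw)}{2\sinh(dw/a)\sinh(dw/a')}.
\]
The second factor has simple poles at $w=\pi ik\beta$ and no others. Its residues are $(-1)^k\beta/2$, because $aa'+a+a'$ is odd. So the difference equals $\log(1+e^{2\pi\beta x})$, which is \eqref{diff}.
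\end{proof}

\begin{Rem}
The zeros of $\Psi$ are purely imaginary and begin at $-i/(2d)$. For real $b$ the zeros of $\Phi_b$ have modulus at least $1$, and for non-real $b$ they are not collinear. Hence $\Psi$ is not one of Faddeev's functions.
\end{Rem}

\section{Pentagon Relation}\label{exist}

\subsection{Fourier transform of the pentagon relation}

Let $A$ be the algebra of Fourier transforms of $L^1$ functions. Feichtinger's algebra $S_0(\R^n)$ consists of the $\alpha$ with $\sum_j\|\chi_j\alpha\|_A<\infty$, where $\{\chi_j\}$ is a smooth partition of unity formed by the integer translates of a compactly supported function. We write $S_0=S_0(\R)$ and use these standard facts \cite{Fe,Gr}.
\begin{itemize}
\item $\cS\subset S_0\subset L^1$ densely. Translations and modulations act on $S_0$ by uniformly bounded, strongly continuous groups.
\item $S_0(\R^n)$ is preserved by partial Fourier transforms, linear changes of variables and multiplication by $e^{\pi iv^2}$, and $S_0(\R^2)$ is the projective tensor product $S_0\hat\otimes S_0$.
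\item The dual $S_0'$ contains $L^\infty$. For each nonzero $\chi\in C_c^\infty$, the expression $\sup_s\|\chi(\bp-s)g\|_\infty$ is an equivalent norm on it.
\end{itemize}

Fix a measurable $f$ with $|f|=1$, and put
\[
k(s,r)=f(r+s)\overline{f(r)}.
\]
On each unit interval, $s\mapsto\int k(s,r)\alpha(r)dr$ is a sum of convolutions of $L^2$ functions. Its local $A$-norm is therefore at most $C\sum_j\|\chi_j\alpha\|_2\le C'\|\alpha\|_{S_0}$. Hence $\theta\mapsto\int k(s,r)\theta(s,r)dr$ is bounded from $S_0(\R^2)$ to $S_0$. In particular $\hat g(s)k(s,r)$ is defined for every $g\in S_0'$. Since
\[
e^{2\pi is\bz}=e^{2\pi is\bx}k(s,\bp),\qquad e^{2\pi i(s-v)\bx}e^{2\pi iv\by}=e^{2\pi is\bx}e^{2\pi iv\bp+\pi iv^2},
\]
for bounded $g$ the equation
\begin{equation}\label{chareq}
g(\bz)=g(\bx)g(\by)
\end{equation}
is equivalent to the identity of distributions in $(s,r)$
\begin{equation}\label{four}
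\hat g(s)k(s,r)=\int\hat g(s-v)\hat g(v)e^{2\pi ivr+\pi iv^2}dv.
\end{equation}
For $g\in S_0'$, testing \eqref{four} against $\overline{\hat\psi'(r+s)}\hat\psi(r)$ gives \eqref{chareq} a meaning as an equality of sesquilinear forms on $\cS$. Here $(\psi,g(\bz)\psi)=\langle g,|\psi_z|^2\rangle$. Also $(\psi',g(\bx)g'(\by)\psi)=\langle g\otimes g',K\rangle$ for a Schwartz function $K$, so this form is jointly weak* continuous in $g,g'$ on bounded sets.

Wiener's lemma, that an element of $A$ is locally invertible wherever it is nonzero, has the following consequence.

\begin{Lem}\label{wiener}
Let $k'$ be a linear combination of kernels of the same form as $k$, and let $g\in S_0'$. If $\hat g(s)k'(s,r)=0$ for $s$ near a point $s_0\in\supp\hat g$, then $k'(s_0,r)=0$ for a.e.\ $r$.
\end{Lem}

\subsection{The tau-beta integral}

In this subsection $f=\Psi$ and $Q=1/d$. Define
\[
F(v)=\frac{c\,e^{\pi Qv}}{\Psi(v-iQ/2)},
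\]
with $c$ chosen so that $F(v)\sim-1/(2\pi iv)$ as $v\to0$. In the strip $|\Im v|<Q$, the function $F$ has no zeros and no other pole. The numbers $\beta_j(\beta_j-Q)$ are $1,3,7$, all odd. So \eqref{diff} gives
\begin{equation}\label{Frec}
F(v+i\beta)=q(e^{2\pi\beta v}-1)F(v),\qquad q=e^{\pi i\beta^2},\quad\beta\in\{\beta_1,\beta_2,\beta_3\}.
\end{equation}
In horizontal strips, $F(v)\sim ce^{\pi Qv}$ as $\Re v\to-\infty$. By \eqref{inv}, $F(v)\sim c'e^{-\pi iv^2}$ with $c'\neq0$ as $\Re v\to+\infty$.

\begin{Prop}\label{tau}
For real $s\ne0$, the Fourier transform of $k(s,\cdot)$ is
\begin{equation}\label{taubeta}
e^{\pi iv^2}\,\frac{F(v+i0)F(s-v+i0)}{F(s)}.
\end{equation}
Moreover $\hat\Psi(v)=F(v+i0)$.
\end{Prop}

\begin{proof}
Write $k(r)=\Psi(r+s)/\Psi(r)$. By Proposition \ref{PsiProp}(b) and \eqref{inv}, $k$ has expansions in exponentials with polynomial coefficients at both ends, uniformly in horizontal strips. The leading terms are $1$ at $-\infty$ and $e^{2\pi isr+\pi is^2}$ at $+\infty$. So the integrals of $k(r)e^{-2\pi ivr}$ over the two half lines continue meromorphically in $v$. Let $I(v)$ be their sum. In $|\Im v|<6Q$ it has simple poles at $0$ and $s$ only, and it is bounded away from them in smaller strips. The Fourier transform of $k$ is $I$, taken above the pole at $0$ and below the pole at $s$.

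Let $\beta=\beta_j$. The function
\[
W(r)=\frac{\Psi(r+s)}{\Psi(r+i\beta)}=k(r)(1+qe^{2\pi\beta r})
\]
is holomorphic for $-\beta\le\Im r\le0$, and $W(r-i\beta)=k(r)(1+q^{-1}e^{2\pi\beta(r+s)})$. Shift each half-line integral of $W(r)e^{-2\pi ivr}$ by $-i\beta$. The two vertical segments cancel, and we get
\[
I(v)+q^{-1}e^{2\pi\beta s}I(v+i\beta)=e^{2\pi\beta v}\bigl(I(v)+qI(v+i\beta)\bigr).
\]
By \eqref{Frec}, $J(v)=e^{\pi iv^2}F(v)F(s-v)$ satisfies the same equation. So $I/J$ has periods $i\beta_1,i\beta_2,i\beta_3$. Since $\gcd(6,10,15)=1$, it has period $iQ$.

The ratio $I/J$ is holomorphic in $|\Im v|<Q$, hence entire, and it is a Laurent series in $e^{2\pi dv}$. The asymptotics of $F$ show that it is $O(e^{\pi Q|\Re v|})$. It is therefore constant. The residues at $v=0$ give $I=J/F(s)$, which proves \eqref{taubeta}.

Now let $s\to-\infty$. Then $k(s,\cdot)\to\overline\Psi$ as tempered distributions, so $\overline\Psi$ has Fourier transform $e^{\pi iv^2-\pi Qv}F(v+i0)$. Thus $\hat\Psi$ is the boundary value from above of $e^{-\pi iv^2+\pi Qv}\overline{F(-\bar v)}$. By \eqref{inv} and $\overline{\Psi(\bar x)}=1/\Psi(x)$, this function is a constant multiple of $F(v)$. Its residue at $0$ shows that the constant is $1$.
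\end{proof}

\begin{Thm}\label{Psipent}
The function $\Psi$ satisfies the pentagon relation \eqref{pent}.
\end{Thm}

\begin{proof}
By Proposition \ref{tau}, \eqref{four} holds for $g=\Psi$ on the set $s\ne0$. Therefore, for $\psi,\psi'\in\cS$, the bounded function
\[
t\longmapsto\bigl(\psi',(\Psi_t(\bz)-\Psi_t(\bx)\Psi_t(\by))\psi\bigr)
\]
has Fourier transform supported at $0$. So it is constant. It tends to $0$ as $t\to-\infty$, because $\Psi_t\to1$ boundedly and pointwise.
\end{proof}

\section{Characters}\label{char}

From now on $f$ is a solution of \eqref{pent} with $|f|=1$ which is not a.e.\ equal to $1$.

\subsection{Inversion relation}

\begin{Def}
A \emph{character} is an element $g\in S_0'$ satisfying \eqref{four}. We write $\Sigma$ for the set of characters, with the weak* topology. It contains $0$, $1$ and every translate $f_t$.
\end{Def}

For $\rho,\sigma\in S_0$, let $\theta\in S_0(\R^2)$ be determined by
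\[
\int\theta(s,r)e^{2\pi ivr+\pi iv^2}dr=\check\rho(s-v)\check\sigma(v).
\]
Define $\rho\star\sigma$ by $(\rho\star\sigma)^\vee(s)=\int k(s,r)\theta(s,r)dr$. This is a bounded bilinear product on $S_0$, and \eqref{four} says that
\[
\langle g,\rho\star\sigma\rangle=\langle g,\rho\rangle\langle g,\sigma\rangle.
\]
Hence $\Sigma$ is norm bounded, compact and metrizable. Translation is a continuous flow on $\Sigma$.

\begin{Lem}\label{support}
If $g\in\Sigma$ is nonzero, then $E_g=\supp\hat g$ is a closed subsemigroup of $\R$ containing $0$.
\end{Lem}

\begin{proof}
Take the Fourier transform of \eqref{four} in $r$. The right side has support $\{(s,v):v,\ s-v\in E_g\}$, and the left side is supported in $s\in E_g$. So $E_g+E_g\subset E_g$. By Lemma \ref{wiener}, also $E_g\subset\overline{E_g+E_g}$. A closed subsemigroup with elements of both signs is a group. If instead $E_g$ lies in $[0,\infty)$ or $(-\infty,0]$, its point $s_0$ nearest to $0$ satisfies $s_0=2s_0$.
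\end{proof}

\begin{Prop}\label{invProp}
The function $f$ satisfies \eqref{inv} a.e.\ on $\R$. Consequently
\begin{equation}\label{ksym}
k(s,r)=e^{2\pi isr+\pi is^2}k(s,-r-s).
\end{equation}
\end{Prop}

\begin{proof}
Substituting $s-v$ for $v$ in \eqref{four} shows that $\hat f(s)$ annihilates the difference of the two sides of \eqref{ksym}. By Lemma \ref{wiener}, \eqref{ksym} holds for $s\in E_f$. This says that every $s\in E_f$ is a period of $f(r)f(-r)e^{-\pi ir^2}$. If $E_f$ generates a dense subgroup, that function is constant.

Otherwise $f$ is periodic. Its mean $c_0$ is nonzero, since $0\in E_f$. The part of \eqref{four} at $s=0$, averaged over $r$, gives $c_0=c_0^2$. So $c_0=1$, and $|f|=1$ forces $f=1$, which we have excluded.
\end{proof}

\subsection{Characters near the trivial one}

\begin{Lem}\label{shilov}
The point $1$ is not isolated in $\Sigma$.
\end{Lem}

\begin{proof}
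Let $\mathcal J$ be the set of $\rho\in S_0$ with $\langle f_t,\rho\rangle=0$ for all $t$. It is a closed ideal for $\star$. The quotient $\mathcal A=S_0/\mathcal J$ embeds in the algebra of functions of $t$, so it is a commutative associative Banach algebra. Its spectrum is a subspace of $\Sigma$. If $\rho\in\mathcal J$ then $\check\rho\hat f=0$, so $\check\rho(0)=0$ by Lemma \ref{support} and Wiener's lemma. Thus $1$ lies in the spectrum of $\mathcal A$.

Suppose $1$ is isolated. Shilov's idempotent theorem \cite[\S3.5]{Kan} states that the indicator function of any compact open subset of the spectrum is the Gelfand transform of an idempotent. So some $e\in\mathcal A$ has $\langle1,e\rangle=1$ and $\langle f_t,e\rangle=0$ for all $t$. The second condition means $e=0$, a contradiction.
\end{proof}

\begin{Lem}\label{small}
There are a seminorm $|\cdot|_*$ on $S_0'$, weak* continuous on bounded sets, and $\delta>0$, such that $\sup_t|g_t-1|_*>\delta$ for every character $g\ne1$.
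\end{Lem}

\begin{proof}
Put $u=g-1$, so that $u(\bz)=u(\bx)+u(\by)+u(\bx)u(\by)$. Fix a small $\eta>0$ and a nonzero $\chi\in C_c^\infty(-\eta,\eta)$. Let $u^s=\chi(\bp-s)u$ and $M=\sup_s\|u^s\|_\infty>0$. After translating $g$ we may fix $s$ with $|u^s(0)|\ge(1-\eta)M$. Integrating the translated identities gives
\begin{gather*}
u^s(\bz)=u^s(\bx)+u^s(\by)+N,\\
N=\int\check\chi(t)e^{2\pi ist}u_{-t}(\bx)u_{-t}(\by)\,dt.
\end{gather*}
Take $\psi=2^{1/4}e^{-\pi x^2}$ and $\psi'=(e^{2\pi is\bx}+e^{2\pi is\by})\psi$. Then
\[
\|\psi'\|^2=2+2e^{-\pi s^2/2}\cos\pi s^2\ge2-2e^{-\pi/4}>1.08.
\]
Bernstein's inequality gives $|u^s(x)-u^s(0)e^{2\pi isx}|\le2\pi\eta M|x|$. Hence
\[
\|(u^s(\bx)+u^s(\by))\psi-u^s(0)\psi'\|\le C\eta M
\]
with an absolute constant $C$. On the other hand $\|u^s(\bz)\|\le M$. Pairing with $\psi'$, we find $|(\psi',N\psi)|\ge cM$ for an absolute $c>0$, once $\eta$ is fixed small enough.

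Now write $(\psi,a(\bx)a'(\by)\psi)=\sum_j\langle a,\alpha_j\rangle\langle a',\alpha_j'\rangle$ with $\sum\|\alpha_j\|_{S_0}\|\alpha_j'\|_{S_0}<\infty$. Define
\[
|a|_*=\sum_j\bigl(\|\alpha_j'\|_{S_0}|\langle a,\alpha_j\rangle|+\|\alpha_j\|_{S_0}|\langle a,\alpha_j'\rangle|\bigr).
\]
The number $(\psi',u_t(\bx)u_t(\by)\psi)$ is the sum of two such forms, with
\[
(a,a')=(e^{-2\pi isx}u_t,\,u_t)\quad\text{and}\quad(a,a')=(u_{t-s},\,e^{-2\pi isx}u_t).
\]
In each, the modulated factor has $S_0'$-norm at most $C_\eta M$. So $|(\psi',N\psi)|\le C_\eta'M\sup_t|u_t|_*$. Comparing the two bounds proves the lemma.
\end{proof}

\begin{Def}
A character $g\ne1$ is a \emph{left character} if $g_t\to1$ as $t\to-\infty$. It is a \emph{right character} if $g_t\to1$ as $t\to+\infty$.
\end{Def}

The first two parts of the next lemma use the exit time argument from the Butler--McGehee lemma in topological dynamics.

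\begin{Lem}\label{ends}
\begin{enumerate}[(a)]
\item There exists a left character or a right character.
\item If $g\ne1$ is a character and $1$ is a limit point of $g_t$ as $t\to+\infty$, then there exists a right character.
\item If $g$ is a left or right character, then $0$ is an accumulation point of $E_g$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathcal U=\{g\in\Sigma:|g-1|_*\le\delta\}$. If a half orbit stays in $\mathcal U$, its limit set consists of whole orbits in $\mathcal U$. By Lemma \ref{small} that limit set is $\{1\}$.

(a) By Lemma \ref{shilov} there are characters $g^n\to1$ different from $1$. Choose $t_n$ of least modulus with $|g^n_{t_n}-1|_*=\delta$. Then $|t_n|\to\infty$, and we may assume that all $t_n$ have the same sign. Any limit point $g$ of $g^n_{t_n}$ has $|g-1|_*=\delta$ and has a half orbit in $\mathcal U$.

(b) If $g_t\in\mathcal U$ for all large $t$, then $g$ is a right character. Otherwise take $t_n\to\infty$ with $g_{t_n}\to1$. Let $t_n'$ be the last time before $t_n$ at which $|g_t-1|_*=\delta$. Then $t_n-t_n'\to\infty$, so any limit point of $g_{t_n'}$ is a right character.

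(c) The character $g$ is not periodic, so $E_g$ is not a discrete group. If $0$ were isolated in $E_g$, then $E_g$ would lie on one side of $0$ and have a nonzero point $s_0$ nearest to $0$. Since $g_t\to1$ at one end, the part of $\hat g$ at $0$ is the unit point mass. Near $s=s_0$, equation \eqref{four} then reads
\[
\hat g(s)\bigl[k(s,r)-1-e^{2\pi isr+\pi is^2}\bigr]=0.
\]
By Lemma \ref{wiener} the bracket vanishes at $s_0$. This contradicts $|k|=1$.
\end{proof}

\begin{Lem}\label{ergodic}
Let $P$ be an ergodic translation invariant probability measure on $\Sigma$, other than the point mass at $1$. Then $\int g\,dP(g)=0$.
\end{Lem}

\begin{proof}
The barycenter is translation invariant, so it is a constant $c$. Let $e^{2\pi itH}$ be the translation group on $L^2(P)$. For $\check\rho\in C_c^\infty$ put $a_\rho(g)=\langle g,\rho\rangle$. Fix an even probability density $\alpha$ with $\check\alpha\in C_c^\infty$. Put $\alpha_L(r)=\alpha(r/L)/L$ and $m_L(s)=\int k(s,r)\alpha_L(r)dr$. Testing \eqref{four} against $\check\rho(s)\alpha_L(r)$ gives
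\[
(m_L(H)a_\rho)(g)=\langle g,w_L\rho\rangle,\qquad\text{where }\hat w_L(v)=\hat g(v)\check\alpha(Lv)e^{\pi iv^2}.
\]
The functions $w_L$ are bounded uniformly in $g$ and $L\ge1$, and each of their derivatives is $O(1/L)$. By the mean ergodic theorem, $w_L(0)\to c$ in $L^2(P)$. Therefore $m_L(H)a_\rho\to ca_\rho$ in $L^2(P)$.

Since $m_L(0)=1$, integrating over $P$ gives $c=c^2$. Suppose $c=1$. For $s\ne0$, substituting $-r-s$ for $r$ and using \eqref{ksym} gives
\[
m_L(s)=\int k(s,r)\,\frac{1+e^{-2\pi isr-\pi is^2}}2\,\alpha_L(r)\,dr+o(1).
\]
So $\limsup_L|m_L(s)|\le2/\pi$. By Fatou's lemma the spectral measure of $a_\rho$ is concentrated at $0$. Hence every $a_\rho$ is constant and $P$ is the point mass at $1$, contrary to assumption.
\end{proof}

\subsection{Limit at infinity}

\begin{Thm}\label{limit}
After replacing $f(x)$ by $f(-x)$ if necessary, $f_t\to1$ in $L^2_{loc}$ as $t\to-\infty$.
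\end{Thm}

\begin{proof}
Reflection exchanges left and right characters. So by Lemma \ref{ends}(a) we may assume that there is a left character $g$. Let $\psi$ be a Gaussian of norm one, and consider the probability densities $\nu_r=|f(\bp+r)^*\psi|^2$. Conjugating \eqref{chareq} by $e^{-2\pi ir\bx}$ gives
\begin{equation}\label{markov}
\langle g_t,\nu_r\rangle=(\psi,g_t(\bx)g_{t+r}(\by)\psi).
\end{equation}
As $r\to-\infty$ the right side tends to $\langle g_t,|\psi|^2\rangle$, boundedly in $t$. Hence, for $\rho\in S_0$, both $a(t)=\langle g_t,\rho\rangle$ and $a(t)=\langle g_t-1,\rho\rangle$ satisfy
\begin{equation}\label{harm}
\lim_{r\to-\infty}\int a(t+\xi)\nu_r(\xi)d\xi=\int a(t+\xi)|\psi(\xi)|^2d\xi.
\end{equation}

\emph{Step 1: no mass of $\nu_r$ escapes to $-\infty$.} Let $\epsilon>0$. By Lemma \ref{ends}(c), we can choose $a(t)=\langle g_t-1,\rho\rangle$ nonzero with spectrum in an arbitrarily small interval around $0$. By Bernstein's inequality, we may then arrange that the right side of \eqref{harm} has modulus greater than $(1-\epsilon)\|a\|_\infty$ for some $t$. Since $a(-\infty)=0$, it follows that
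\begin{equation}\label{tight}
\liminf_{r\to-\infty}\int_{-R}^\infty\nu_r\ge1-\epsilon\qquad\text{for large }R.
\end{equation}

\emph{Step 2: there is no right character.} Suppose $g'$ is one. Apply \eqref{markov} to $g'$, with $t-r$ in place of $t$. This gives $\langle g'_{t-r},\nu_r\rangle\to\langle g'_t,|\psi_y|^2\rangle$ as $r\to-\infty$. The argument of Step 1 now yields $\liminf\int_{-\infty}^{r+R}\nu_r\ge1-\epsilon$ for large $R$. For $\epsilon<1/2$ this contradicts \eqref{tight}.

\emph{Step 3: no mass escapes to $+\infty$.} Let $\Omega$ be the set of limit points of $g_t$ as $t\to+\infty$. By Step 2 and Lemma \ref{ends}(b), $1\notin\Omega$. By Lemma \ref{ergodic}, every invariant probability measure on $\Omega$ has barycenter $0$. Therefore $\frac1T\int_0^Tg'_\tau\,d\tau\to0$ weak*, uniformly in $g'\in\Omega$. Averaging the translates of a test function over a long interval, we obtain $\rho$ such that $a(t)=\langle g_t,\rho\rangle$ satisfies
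\[
a(-\infty)=1,\qquad\limsup_{t\to+\infty}|a(t)|\le\epsilon.
\]
Let $r_n\to-\infty$ be any sequence along which $f_{r_n}\to h$ weak* in $L^\infty$. Then $\nu_{r_n}\to\nu=|h(\bp)^*\psi|^2$ boundedly and pointwise. By \eqref{harm} and \eqref{tight},
\[
\Bigl|\int a(t+\xi)\bigl(|\psi(\xi)|^2-\nu(\xi)\bigr)d\xi\Bigr|\le\epsilon.
\]
Letting $t\to-\infty$ and then $\epsilon\to0$ gives $\int\nu=1$. So $|h|=1$ a.e., and $f_{r_n}\to h$ in $L^2_{loc}$.

\emph{Step 4: $h=1$.} Replace $r$ by $r+r_n$ in \eqref{four} and pass to the limit. Since $g_{r_n}\to1$, we obtain $\hat g(s)\bigl[h(r+s)\overline{h(r)}-1\bigr]=0$. So every point of $E_g$ is a period of $h$. By Lemma \ref{ends}(c), $h$ is constant. It is also a nonzero character, so $h=1$.
\end{proof}

\section{Recovering the Quantum Plane}\label{recover}

We now assume that $f_t\to1$ as $t\to-\infty$. Put
\[
u=f-1,\qquad\epsilon(t)=\|u\|_{L^2[t,t+1]},
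\]
and let $\beta_0\in[0,\infty]$ be the supremum of the $\lambda$ such that $\epsilon(t)=O(e^{2\pi\lambda t})$ as $t\to-\infty$. The pentagon relation takes the form
\begin{equation}\label{lin}
u_t(\bz)=u_t(\bx)+f_t(\bx)u_t(\by).
\end{equation}
On Fourier transforms, $e^{2\pi\beta\bx}$ and $e^{2\pi\beta\by}$ send $\hat\psi(r)$ to
\begin{equation}\label{shift}
\hat\psi(r+i\beta)\qquad\text{and}\qquad e^{2\pi\beta r+\pi i\beta^2}\hat\psi(r+i\beta).
\end{equation}

\subsection{Analytic continuation}

\begin{Lem}\label{strip}
If $\beta_0>0$, then $f$ is the boundary value of a function holomorphic in $-\beta_0<\Im r<0$. This function satisfies $|f(r-i\lambda)|\le1+e^{2\pi\lambda r}$ for $r\in\R$ and $0<\lambda<\beta_0$.
\end{Lem}

\begin{proof}
By \eqref{lin}, $\|u_t(\bz)\psi\|\le\|u_t(\bx)\psi\|+\|u_t(\by)\psi\|$. Take the norm in $L^2(e^{-4\pi\lambda t}dt)$ and cancel the finite nonzero constant $(\int|u|^2e^{-4\pi\lambda t}dt)^{1/2}$. For $\psi\in\cW$ we get
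\[
\|e^{2\pi\lambda\bz}\psi\|\le\|e^{2\pi\lambda\bx}\psi\|+\|e^{2\pi\lambda\by}\psi\|.
\]
By the Paley--Wiener theorem, $\bar f\hat\psi$ extends to the Hardy class of the strip $0<\Im r<\lambda$. Taking $\psi$ Gaussian gives the holomorphic extension of $\bar f$, and that of $f$ follows by conjugation. For the bound, use \eqref{shift} with $\hat\psi(r+i\lambda)=e^{-n(r-r_0)^2}$ and let $n\to\infty$.
\end{proof}

\begin{Lem}\label{finite}
We have $\beta_0<\infty$.
\end{Lem}

\begin{proof}
Otherwise $u$ is holomorphic in the lower half plane and bounded in its left quadrant. Also
\[
U(\xi)=\int_{-\infty}^{-1}u(r)r^{-2}e^{-\xi(r+1)}dr
\]
is entire. For $\Re\xi<0<\Im\xi$ we may rotate the contour to the ray $-1-i\R_{\ge0}$. The rotated integral is holomorphic and bounded in the whole half plane $\Im\xi>0$. So $U$ is bounded on $\R$.

Since $|f|=1$, we have $\Re u=-\frac12|u|^2$ on $\R$. Letting $\xi\to+\infty$ in $\Re U(\xi)$ shows that $u=0$ a.e.\ on $(-\infty,-1)$. Then $u=0$ identically, a contradiction.
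\end{proof}

\subsection{The difference equation}

\begin{Thm}\label{diffThm}
We have $\beta_0>0$. There is $\beta\in\C$ with $\Re\beta=\beta_0$ such that \eqref{plane} holds for all $\psi\in\cW$. The function $f$ extends meromorphically to $\C$, has no poles on $\R$, and satisfies \eqref{diff} with this $\beta$.
\end{Thm}

\begin{proof}
\emph{Step 1: rescaling.} Fix $n$. Let $w_T$ be the continuous function that equals $e^{2\pi(\beta_0+1/n)t}$ for $t\ge T$ and is a multiple of $e^{2\pi(\beta_0-1/n)t}$ for $t\le T$. The supremum of $\epsilon/w_T$ is finite, and it tends to infinity as $T\to-\infty$. So for very negative $T$, the ratio exceeds half of its supremum at some point $t_n<-n$. Then
\[
\epsilon(t_n+\tau)\le2\epsilon(t_n)e^{2\pi(\beta_0\tau+|\tau|/n)}\qquad(\tau\in\R).
\]
The functions $v_n=u_{t_n}/\epsilon(t_n)$ have norm one in $L^2[0,1]$. Along a subsequence they converge weakly in $L^2_{loc}$ to some $v$ with $\|v\|_{L^2[\tau,\tau+1]}\le2e^{2\pi\beta_0\tau}$.

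Let $\psi\in\cW$. Then $\psi$ and $\psi_y$ have Gaussian decay, and $\psi_z$ is bounded and continuous. Also $f_{t_n}(\bx)\to1$ strongly, together with its adjoint. So \eqref{lin} gives in the weak limit
\begin{equation}\label{prim}
v(\bz)\psi=v(\bx)\psi+v(\by)\psi.
\end{equation}

\emph{Step 2: $v\ne0$.} Let $\chi\in C_c^\infty(\R)$, and let $P_\pm$ be the spectral projections of $\bp$ for the two half lines. We use three facts.
\begin{enumerate}[(i)]
\item $\|a(\bp)\chi(\bx)\|\le C_\chi\sup_t\|a\|_{L^2[t,t+1]}$, by the Plancherel--P\'olya inequality. This operator is Hilbert--Schmidt if $a\in L^2$. So it is compact if the local norms of $a$ tend to $0$ at both ends. The same holds for any two of $\bx,\by,\bp$.
\item $P_\mp\chi(\bx)P_\pm$ and $P_\mp\chi(\by)P_\pm$ are Hilbert--Schmidt. Their kernels have modulus $|\hat\chi(r-r')|$, with $r$ and $r'$ of opposite signs.
\item $P_+\chi(\by)1_{\bx>0}$ is Hilbert--Schmidt. Its kernel from position $x>0$ to momentum $r>0$ decays rapidly in $r+x$.
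\end{enumerate}
By \eqref{inv}, the local norms of $f(r)-1_{r<0}-\kappa e^{\pi ir^2}1_{r>0}$ tend to $0$ at both ends. So (i) and (ii) give
\begin{equation}\label{modK}
\chi(\bz)=P_-\chi(\bx)+P_+\chi(\by)+\text{a compact operator}.
\end{equation}

Suppose $v=0$. Then $v_n(\bx)\psi$, $v_n(\by)\psi$ and $v_n(\bz)\psi$ tend weakly to $0$. The first two sequences have uniformly small tails in $\bx$ and in $\by$ respectively. So by (i), $\chi(\by)v_n(\bx)\psi$ and $\chi(\bx)v_n(\by)\psi$ tend to $0$ in norm. Moreover $P_+\chi(\by)u_{t_n}(\bx)\to0$ in operator norm, by (i) on $\bx\le0$ and by (iii) on $\bx>0$. Applying \eqref{modK} to \eqref{lin}, we obtain
\[
\chi(\bz)v_n(\bz)\psi=P_-\chi(\bx)v_n(\bx)\psi+P_+\chi(\by)v_n(\by)\psi+o(1).
\]
Taking norms,
\begin{equation}\label{local}
\|\chi v_n\psi_z\|\le\|\chi v_n\psi\|+\|\chi v_n\psi_y\|+o(1).
\end{equation}
The functions $1$, $e^{\pi ir^2}$ and $f$ are linearly independent, since $f_t\to1$ and $f\ne1$. So for any $x_0\in\R$ there is $\psi\in\cW$ with $\psi(x_0)=\psi_y(x_0)=0$ and $\psi_z(x_0)\ne0$. For $\chi$ supported close enough to $x_0$, \eqref{local} gives $\|\chi v_n\|\to0$. Thus $v_n\to0$ in $L^2_{loc}$, contrary to the normalization.

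\emph{Step 3: an exponential solution.} Consider the $w\in L^\infty$ for which $v=e^{2\pi\beta_0x}w$ satisfies \eqref{prim} for all $\psi\in\cW$. They form a translation invariant subspace. It is weak* closed, as one sees by testing \eqref{prim} against vectors compactly supported in $\bz$. It is nonzero, because we can mollify the $v$ of Step 1. By Wiener's Tauberian theorem, every nonzero weak* closed translation invariant subspace of $L^\infty(\R)$ contains some $e^{2\pi i\tau x}$. This proves \eqref{plane} with $\beta=\beta_0+i\tau$.

\emph{Step 4: continuation.} By \eqref{shift}, equation \eqref{plane} says that $\varphi=\bar f$ satisfies
\[
\varphi(r+i\beta)=(1+e^{2\pi\beta r+\pi i\beta^2})\varphi(r)\qquad\text{for a.e.\ }r\in\R.
\]
If $\beta_0=0$, both values of $\varphi$ have modulus one, which is impossible. So $\beta_0>0$, and the equation relates the $L^2_{loc}$ boundary values of a function holomorphic in $0<\Im r<\beta_0$. By Morera's theorem it continues $\varphi$ meromorphically to $\C$. As $|\varphi|=1$ on $\R$, there are no real zeros or poles, and $f=1/\varphi$ satisfies \eqref{diff}.
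\end{proof}

\section{Classification}\label{class}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The listed functions are solutions, by Proposition \ref{Phi}(e) and Theorem \ref{Psipent}. Conversely, let $f\ne1$ be a solution, reflected as in Theorem \ref{limit}. Take $\beta$ from Theorem \ref{diffThm}.

The ratio $f/\Phi_\beta$ has period $i\beta$, so it is a meromorphic function $h$ of $w=e^{2\pi x/\beta}\in\C^*$. The strip $-\beta_0<\Im x\le0$ is a fundamental domain for this period. By Lemma \ref{strip} and Proposition \ref{Phi}(d), $h$ is bounded near $w=0$, and then $h(0)=1$. By \eqref{inv}, $h(w)h(1/w)$ is constant. So $h$ is rational.

Since $f$ has no poles in the strip, the poles of $h$ come from zeros of $\Phi_\beta$ there. These zeros are simple. They lie at $-i(\beta/2+\sigma/\beta)$, for half integers $\sigma$ with $0<\sigma<|\beta|^2/2$. The zeros of $h$ are the reciprocals of its poles. Hence, for some set $N$ of these half integers,
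\begin{equation}\label{rat}
f(x)=\Phi_\beta(x)\prod_{\sigma\in N}\frac{1+e^{-2\pi i\sigma/\beta^2}w}{1+e^{2\pi i\sigma/\beta^2}w}.
\end{equation}
In particular $f=\Phi_\beta$ if $|\beta|\le1$.

\emph{Case 1: $\beta$ is not real.} By \eqref{rat}, the zeros of $f$ form the set $-iZ$ and its poles the set $iZ$, where
\[
Z=\bigl\{\beta/2+m\beta+\sigma/\beta:\ m\ge0,\ \sigma\in((\tfrac12+\Z_{\ge0})\setminus N)\cup(-N)\bigr\}.
\]
As $|f|=1$ on $\R$, the poles are the conjugates of the zeros, so $\overline Z=Z$. The differences of elements of $Z$ generate the lattice $\Z\beta+\Z\beta^{-1}$. This lattice therefore contains $\bar\beta=|\beta|^2\beta^{-1}$ and $\bar\beta^{-1}=|\beta|^{-2}\beta$. Thus $|\beta|=1$, and $f$ is of type (b).

\emph{Case 2: $0<\beta\le1$.} Then $f$ is of type (a).

\emph{Case 3: $\beta>1$.} Move the contour defining $\Phi_\beta$ upwards and use \eqref{rat}. As $x\to-\infty$, for every $\lambda<\beta$,
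\[
\log f(x)=\sum_{1\le j<\beta^2}\frac{(-1)^jP(e^{2\pi ij/\beta^2})}{2ij\sin(\pi j/\beta^2)}\,e^{2\pi jx/\beta}+O(e^{2\pi\lambda x}),
\]
where
\[
P(z)=1+(z^{1/2}-z^{-1/2})\sum_{\sigma\in N}(z^\sigma-z^{-\sigma}).
\]
Since $\beta=\beta_0$, the definition of $\beta_0$ forces
\begin{equation}\label{roots}
P(e^{2\pi ij/\beta^2})=0\qquad\text{for all integers }1\le j<\beta^2.
\end{equation}
In particular $N$ is not empty. Let $n=\max N+\frac12$. Then $z^nP(z)$ is a monic integer polynomial of degree $2n<\beta^2+1$. It satisfies $P(1)=1$ and $P(z)=P(1/z)$.

If $\beta^2=m$ is an integer, \eqref{roots} makes $z^nP(z)$ divisible by $1+z+\dots+z^{m-1}$ in $\Z[z]$. Then $m$ divides $P(1)=1$, which is impossible. So $\beta^2$ is not an integer. With $m=\lfloor\beta^2\rfloor$, the $2m$ roots $e^{\pm2\pi ij/\beta^2}$, $1\le j\le m$, are then distinct. Hence
\[
2m\le2n<m+2,
\]
and so $m=n=1$. Thus $N=\{\frac12\}$ and $P(z)=z-1+z^{-1}$. Now \eqref{roots} says that $2\cos(2\pi/\beta^2)=1$ with $1<\beta^2<2$. Therefore $\beta^2=6/5$. Comparing \eqref{rat} with \eqref{Psirat} gives $f=\Psi$.
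\end{proof}

\begin{Rem}
By Proposition \ref{invProp}, the inversion relation required in \cite{AK2} follows over $\R$ from the pentagon relation, except for the constant solution. Families (a) and (b) together form one curve, parametrized by $b+b^{-1}\in(0,\infty)$. The classical limit $b\to0$ is one end of this curve. The function $\Psi$ does not lie on it.
\end{Rem}

\subsection{Multiplicative unitary}

The intertwiners of the quantum plane give rise to Kashaev's operator \cite{Ka,FK}. Theorem \ref{main} determines all multiplicative unitaries of the same form.

\begin{Cor}
Let $f$ be measurable with $|f|=1$. The operator
\[
T=e^{2\pi i\bp_1\bx_2}f(\bx_1+\bp_2-\bx_2)^{-1}
\]
on $L^2(\R^2)$ satisfies $T_{12}T_{13}T_{23}=T_{23}T_{12}$ if and only if $f$ is one of the functions in Theorem \ref{main}.
\end{Cor}

\begin{proof}
We follow Kashaev's reduction. Let $S_{jl}=e^{2\pi i\bp_j\bx_l}$, so that $S_{12}S_{13}S_{23}=S_{23}S_{12}$. Put $\xi=\bx_1+\bp_2-\bx_2$ and $\xi'=\bx_2+\bp_3-\bx_3$. Moving the factors $S_{jl}$ to the left gives
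\begin{align*}
T_{23}T_{12}&=S_{23}S_{12}\,\bar f(\xi')\bar f(\xi),\\
T_{12}T_{13}T_{23}&=S_{23}S_{12}\,\bar f(\xi)\bar f(\xi+\xi')\bar f(\xi').
\end{align*}
Since $[\xi,\xi']=\frac1{2\pi i}$, the pair $(\xi,\xi')$ is a multiple of $(\bp,\bx)$. So the two products agree exactly when \eqref{pent} holds.
\end{proof}

\begin{Rem}
For $f=\Psi$, Proposition \ref{PsiProp} and \eqref{shift} give \eqref{plane} for all three exponents $\beta_1,\beta_2,\beta_3$. The modular double is thus replaced by three quantum planes, with $q=e^{6\pi i/5}$, $e^{10\pi i/3}$ and $e^{15\pi i/2}$. We have not studied the invariants of 3-manifolds that the construction of \cite{AK1} may attach to $\Psi$.
\end{Rem}

\end{document}
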